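\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\area}{\operatorname{area}}

\title{Sharp localization beyond the first supercritical stratum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Anderson localization in the sharp regime $\{E: L(E)>\beta(\omega)\}$, for every irrational frequency $\omega$ and almost every phase, when the potential is any trigonometric polynomial of minimal period one. The same holds for every analytic potential of minimal period one, above a coupling that does not depend on $\omega$. We need neither evenness nor a restriction on Avila's acceleration. Double resonances are eliminated by continuing them in the energy to a point where a zero count forbids them.
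\end{abstract}

\maketitle

\section{Introduction}

Let $v$ be a real analytic function on $\T=\R/\Z$, let $\omega$ be irrational, and consider on $\ell^2(\Z)$ the operators
\begin{equation}\label{eq:H}
(H_{\omega,\theta}\phi)_n=\phi_{n+1}+\phi_{n-1}+v(\theta+n\omega)\phi_n,\qquad \theta\in\T .
\end{equation}
We write $L(E)$ for the Lyapunov exponent and $\kappa(E)$ for Avila's acceleration. We put $\beta=\beta(\omega)=\limsup_n q_n^{-1}\log q_{n+1}$, where $p_n/q_n$ are the convergents of $\omega$.

\begin{theorem}\label{thm:main}
Let $\omega$ be irrational and let $v$ have minimal period $1$. Suppose that either
\begin{enumerate}
\item[(a)] $v$ is a trigonometric polynomial, or
\item[(b)] $v=\lambda v_0$ with $v_0$ analytic and $|\lambda|\ge\lambda_0(v_0)$, where $\lambda_0$ does not depend on $\omega$.
\end{enumerate}
Then for almost every $\theta$, $H_{\omega,\theta}$ has pure point spectrum in $\{E:L(E)>\beta(\omega)\}$, and the corresponding eigenfunctions satisfy
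\begin{equation}\label{eq:decay}
\limsup_{|n|\to\infty}\frac{\log|\phi_n|}{|n|}\le-\bigl(L(E)-\beta(\omega)\bigr).
\end{equation}
For an arbitrary analytic $v$ the same holds in $\{E:L(E)>\beta(\omega),\ \kappa(E)=1\}$.
\end{theorem}

The threshold is sharp, since there are no eigenvalues where $L(E)<\beta(\omega)$ \cite{AYZ}. If $v$ has minimal period $1/k$, then \eqref{eq:H} is an operator of the same form with frequency $k\omega$ and a potential of minimal period $1$. The threshold is then $\beta(k\omega)$, which can equal $k\beta(\omega)$. Thus the theorem locates the transition for every nonconstant trigonometric polynomial and every irrational frequency.

Theorem \ref{thm:main} follows from one criterion. Let $v$ be holomorphic in $|\im\theta|<h$, and let $L(E,y)$ be the Lyapunov exponent on the line $\im\theta=y$. By \cite{Av}, $L(E,\cdot)$ is convex and piecewise affine with slopes in $2\pi\Z$. A point where the slope jumps by $2\pi\nu>0$ is a \emph{turning point of multiplicity $\nu$}. It is \emph{simple} if $\nu=1$.

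\begin{definition}\label{def:adm}
An open disk $U\subset\C$ with real center is \emph{admissible} if there is $y_0\in(0,h)$ such that
\begin{enumerate}
\item[(i)] for every $E\in U$, $\pm y_0$ are not turning points of $L(E,\cdot)$;
\item[(ii)] for one $E_1\in U\setminus\R$, all turning points of $L(E_1,\cdot)$ in $(-y_0,y_0)$ are simple.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:crit}
Let $v$ be analytic, $\omega$ irrational and $U$ admissible. Let $\mu$ be the density of states measure. Then $\mu$-almost every $E\in U\cap\R$ with $L(E)>\beta(\omega)$ has the following property. For every $\theta\in\T$, every polynomially bounded solution of $H_{\omega,\theta}\phi=E\phi$ satisfies \eqref{eq:decay}.
\end{theorem}

\subsection{Double resonances at a fixed frequency}
The obstruction to localization at positive Lyapunov exponent is a double resonance, that is, two distant boxes that resonate with the same energy. There are three groups of earlier results.

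\begin{itemize}
\item Bourgain and Goldstein \cite{BG} proved localization on $\{L>0\}$ for all analytic $v$, a fixed phase and almost every frequency. They remove double resonances by varying $\omega$, as do Goldstein and Schlag \cite{GS1,GS2} in their study of zeros of Dirichlet determinants.

\item At a fixed frequency, nonperturbative results for analytic potentials have required $\kappa=1$. For the almost Mathieu operator they are due to Jitomirskaya \cite{Ji}, and the sharp threshold to Avila--You--Zhou \cite{AYZ} and Jitomirskaya--Liu \cite{JL}. For even $v$ and all non-resonant phases, localization on $\{\kappa=1\}$ was proved by Han and Schlag \cite{HS} for Diophantine $\omega$, and by Han \cite{Han} in the whole regime $L>\beta$. Ge and Jitomirskaya \cite{GJ} obtained the sharp transition on $\{\kappa=1\}$ without evenness, for almost every phase. The last sentence of Theorem \ref{thm:main} is a new proof of their result, without duality.

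\item For $\kappa\ge2$ the known results are perturbative. Eliasson \cite{El} proved pure point spectrum. Cao--Shi--Zhang \cite{CSZ} and Li--Wang--You--Zhou \cite{LWYZ} proved Anderson localization; see also \cite{WYZ}. These works assume that $\omega$ is Diophantine and that the coupling is large depending on $\omega$.
\end{itemize}

To our knowledge, parts (a) and (b) are new even for Diophantine frequencies. Their proof has to overcome three difficulties.

\begin{enumerate}
\item The resonant phases at energy $E$ lie near $2\kappa(E)$ orbits of the rotation. Two of these orbits might keep a constant distance as $E$ varies, and then a double resonance would persist. We detect double resonances by a subharmonic function of $E$, which plays the role of the resultants in \cite{El,GS2}. We then alternate the two-constants theorem with a reduction of the scale, in the spirit of the Bernstein--Gonchar uniqueness theorems for rapidly approximable functions. This shows that a double resonance either occurs on a tiny set of energies, or spreads through the upper half plane as far as $E_1$. At $E_1$ it contradicts the relation between zeros and acceleration found in \cite{Av,HS}.

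\item For Liouville frequencies the density of states need not be H\"older continuous, so a set of tiny area is not obviously negligible for $\mu$. We use the same subharmonic function as a test function for $\mu$. Then a weak modulus of continuity of $L$, of the kind in \cite{BJ}, is enough.

\item The threshold $\beta$ requires the resonances at multiples of $q_n$ to be of first order. We discard energies at which finite volume eigenvalues have small slope, following \cite{GS2} and Han--Schlag--Yang \cite{HSY}. The division into weak and strong Liouville scales, and the iteration over peaks of the eigenfunction, follow \cite{JL,Han}.
\end{enumerate}

\subsection{What remains open}
We do not prove Theorem \ref{thm:main} for all analytic $v$ of minimal period $1$ at all couplings. Theorem \ref{thm:crit} misses an energy $E_0$ only if $L(E,\cdot)$ has a multiple turning point near $y=0$ for \emph{every} non-real $E$ near $E_0$. This happens when $v$ has period $1/k$ with $k\ge 2$. We do not know whether it can happen otherwise. Also, our set of phases is not described arithmetically, so for even $v$ and $\kappa=1$ the theorem of \cite{Han} gives more precise information on $\theta$.

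\smallskip
We write $\|x\|=\operatorname{dist}(x,\Z)$ for real $x$, and $D(z,r)$ for open disks. Section \ref{sec:pre} collects preliminaries. Section \ref{sec:over} assembles the proof of Theorem \ref{thm:crit} and deduces Theorem \ref{thm:main}. Double resonances are eliminated in Section \ref{sec:double}. Sections \ref{sec:weak} and \ref{sec:strong} treat the two kinds of scales. Section \ref{sec:LDT} proves the large deviation estimates.

\section{Preliminaries}\label{sec:pre}

\subsection{Continued fractions}
We assume $\beta<\infty$, since otherwise there is nothing to prove. By a \emph{denominator} we mean one of the $q_n$. Recall that
\begin{equation}\label{eq:cf}
\frac1{2q_{n+1}}\le|q_n\omega-p_n|\le\frac1{q_{n+1}},\qquad \|k\omega\|\ge\frac1{2q_n}\quad(0<|k|<q_n).
\end{equation}
For $N\ge2$ let $q=q(N)$ and $q'=q'(N)$ be the consecutive denominators with $q<N\le q'$, and put
\[
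b(N)=\frac1q\log\frac{qq'}{N}.
\]
Then $b(q_n)\to0$. Moreover, for $\sqrt N\le N'\le N$,
\begin{equation}\label{eq:b}
b(N')\le b(N)+C\,\frac{\log(N/N')}{\log N}+o(1)\qquad(N\to\infty).
\end{equation}
Indeed, $q(N')\ge(\log N')/(\beta+1)$ for large $N$. If $q(N')=q(N)$, then \eqref{eq:b} is immediate. Otherwise $q'(N')<N$, so $b(N')\le(\log q(N')+\log(N/N'))/q(N')$. Thus lowering a scale from $N$ to $N^{1-o(1)}$ raises $b$ by at most $o(1)$. We use this without further comment.

\subsection{Cocycles and Lyapunov exponents}
For complex $E$ and $\theta$ let
\[
M(E,\theta)=\begin{pmatrix}E-v(\theta)&-1\\1&0\end{pmatrix},\qquad M_N(E,\theta)=M(E,\theta+(N-1)\omega)\cdots M(E,\theta).
\]
Put $M_{-N}(\theta)=M_N(\theta-N\omega)^{-1}$, $M_{[n,n']}(\theta)=M_{n'-n}(\theta+n\omega)$ and $u_N=N^{-1}\log\|M_N\|$. Then
\[
L(E,y)=\lim_N\int_\T u_N(E,x+iy)\,dx=\inf_N\int_\T u_N(E,x+iy)\,dx .
\]
We have $L(E)=L(E,0)$, and $2\pi\kappa(E)$ is the right derivative of $L(E,\cdot)$ at $0$. We use the following facts.

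\begin{enumerate}
\item[(L1)] $L(E,y)$ is jointly continuous \cite{BJ,AJS}, and $L(\bar E,-y)=L(E,y)$.
\item[(L2)] If $L(E,y)>0$ and $y$ is not a turning point, the cocycle on $\im\theta=y$ is uniformly hyperbolic \cite[Theorem 6]{Av}. Uniform hyperbolicity is an open condition, and is equivalent to the absence of nonzero bounded orbits. Where it holds, $L(\cdot,y)$ is harmonic.
\item[(L3)] For each $\eps>0$, locally uniformly in $(E,\theta)$, the matrix $M_N$ and its first and second derivatives are bounded by $C_\eps e^{(L(E,\im\theta)+\eps)N}$. This follows from (L1), subadditivity, unique ergodicity and Cauchy's estimate.
\item[(L4)] Suppose that on the line $\im\theta=y$ either $\im(E-v)$ does not vanish, or $|E-v|\ge3$. Then $y$ is not a turning point, and $L(E,\cdot)$ has the same slope at $y$ as $\int_\T\log|E-v(x+iy)|\,dx$.
\end{enumerate}

To see (L4), note that the recursion $r(\theta)=E-v(\theta)-1/r(\theta-\omega)$ contracts a half plane in the first case, and the set $|r|\ge2$ in the second. Its invariant solution is holomorphic near the line and has the same winding number as $E-v$. Finally $L(E,y)=\int\log|r(x+iy)|\,dx$.

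By (L4), $L(E,\cdot)$ has slope zero at $y=0$ when $E$ is not real. When $E$ is real it is even. By convexity,
\begin{equation}\label{eq:min}
L(E,y)\ge L(E)\quad\text{for all }E,y .
\end{equation}

\subsection{Density of states}
Let $\mu_\theta$ be the mean of the spectral measures of $H_{\omega,\theta}$ at $\delta_0$ and $\delta_{-1}$. Then $\mu=\int\mu_\theta\,d\theta$. The Thouless formula states that $L(E)=\int\log|E-E'|\,d\mu(E')$. It gives $L(E)>0$ for $E\notin\R$, and
\begin{equation}\label{eq:Th}
\mu([E-r,E+r])\le3\bigl(L(E+ir)-L(E)\bigr),\qquad E\in\R .
\end{equation}
By Shnol's theorem, for $\mu_\theta$-almost every $E$ the equation $H_{\omega,\theta}\phi=E\phi$ has a nonzero polynomially bounded solution. See \cite{DF} for these facts.

\subsection{Resonant points}
For a solution $\phi$ write $\Phi(n)=(\phi_n,\phi_{n-1})^T$. For $n\le x\le n'$ we have
\begin{equation}\label{eq:star}
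\|M_{[n,n']}\|\,|\Phi(x)|\le\|M_{[n,x]}\|\,|\Phi(n')|+\|M_{[x,n']}\|\,|\Phi(n)| .
\end{equation}
To prove this, normalize $w=\Phi(x)$ and insert $I=ww^*+w_\perp w_\perp^*$ between the factors of $M_{[x,n']}M_{[n,x]}$. Then use that $|w_\perp^*A|=|A^{-1}w|$ for $A\in\mathrm{SL}(2,\C)$.

\begin{definition}
A point $(E,\theta)$ is \emph{$m$-resonant} if there is a unit vector $w$ with $|M_n(E,\theta)w|\le3$ for all $|n|\le m$. It is \emph{strongly $m$-resonant} if this holds with $2$ in place of $3$.
\end{definition}

Both properties are inherited by smaller $m$. The following statements hold uniformly on compact sets.
\begin{enumerate}
\item[(R1)] There is $C_1>1$ such that every point within $C_1^{-m}$ of a strongly $m$-resonant point is $m$-resonant.
\item[(R2)] If $(E,\theta)$ is $N$-resonant and $N/10\le j\le 9N/10$, then $u_N(E,\theta-j\omega)\le\frac9{10}L(E,\im\theta)+o(1)$. This follows from \eqref{eq:star} and (L3).
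\item[(R3)] A compact set of uniformly hyperbolic parameters $(E,y)$ carries no $m$-resonant points for large $m$. A line that is not uniformly hyperbolic carries a point that is strongly $m$-resonant for all $m$.
\end{enumerate}

\subsection{Large deviations}
The next four lemmas are proved in Section \ref{sec:LDT}. In the first two, $(E,\im\theta)$ ranges over a compact set $\cK\subset\C\times(-h,h)$, on which the constants may depend.

\begin{lemma}\label{lem:LDT}
For $\eps>0$ there are $\delta,c>0$ such that the following hold for large $N$ with $b(N)\le\delta$.
\begin{enumerate}
\item[(i)] For each $(E,y)$, the set of $x\in\T$ with $u_N(E,x+iy)<L(E,y)-\eps$ has measure less than $e^{-cN}$.
\item[(ii)] For each $E$, the set of $y$ for which such an $x$ exists has measure less than $e^{-cN}$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:res}
For $\eps>0$ there are $\delta,K>0$ such that the following holds for large $N$ with $b(N)\le\delta$. If $u_N(E,\theta)<L(E,\im\theta)-\eps$, then $(E,\theta+k\omega)$ is strongly $[N/K]$-resonant for some $0\le k\le N$.
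\end{lemma}

\begin{lemma}\label{lem:mod}
Let $E$ range over a compact subset of $\C$ on which $L>0$. There are $\delta,c,C>0$ such that for large $N$ with $b(N)\le\delta$,
\[
|E'-E|\le e^{-CN}\quad\Longrightarrow\quad|L(E')-L(E)|\le e^{-cN}.
\]
\end{lemma}

Let $\lambda_{n,i}(\theta)$, $\theta\in\T$, be the eigenvalues of the Dirichlet restriction of $H_{\omega,\theta}$ to $[0,n-1]$. They are simple and analytic in $\theta$.

\begin{lemma}[cf. \cite{GS2,HSY}]\label{lem:sard}
Let $\eps>0$, let $n$ be large and put $\tau=e^{-\eps n}$. The $\tau$-neighborhood of $\{\lambda_{n,i}(\theta):|\lambda_{n,i}'(\theta)|\le\tau\}$ in $\R$ is covered by $9n^5$ intervals of length $6\tau$.
\end{lemma}

\section{An overview of the proof of Anderson localization}\label{sec:over}

\subsection{Proof of Theorem \ref{thm:crit}}
Cover $\{E\in U\cap\R:L(E)>\beta\}$ by countably many of the intervals $J$ given by Theorem \ref{thm:typical}. That theorem shows that $\mu$-almost every $E\in J$ has two non-resonance properties, (I) and (II). Fix such an $E$ with $L(E)>\beta$, a phase $\theta$, a polynomially bounded solution $\phi$, and $\eps>0$.

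Theorem \ref{thm:weak} provides $\delta>0$ such that $|\Phi(\pm x)|\le e^{-(L(E)-\eps)x}$ for all large $x$ with $b(2x)\le\delta$. For all other large $x$, Theorem \ref{thm:strong} gives $|\Phi(\pm x)|\le e^{-(L(E)-\beta-\eps)x}$. This proves \eqref{eq:decay}. \qed

\subsection{Proof of Theorem \ref{thm:main}}
It suffices to cover the spectral energies in question by admissible disks. Indeed, countably many of them suffice, so Theorem \ref{thm:crit} excludes only a $\mu$-null set. That set is $\mu_\theta$-null for almost every $\theta$. For such $\theta$ it contains no eigenvalue, and Shnol's theorem gives the conclusion.

By (L4) and the argument principle, the total multiplicity of the turning points between two lines on which $|E-v|\ge3$ equals the number of zeros of $v-E$ between them. Hence $U$ is admissible if the following condition holds.
\begin{itemize}
\item[($*$)] $|E-v|\ge3$ on $\im\theta=\pm y_0$ for all $E\in U$. For some $E_1\in U\setminus\R$, the zeros of $v-E_1$ in $|\im\theta|<y_0$ are simple, and any two are separated by a horizontal line on which $|E_1-v|\ge3$.
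\end{itemize}

\underline{Case (a).} Write $v=\sum_{|k|\le d}v_kz^k$ with $z=e^{2\pi i\theta}$, $v_{-k}=\bar v_k$ and $v_d\ne0$. For large $|E|$ the equation $v=E$ has $d$ roots near $\infty$ and $d$ roots near $0$. Near $\infty$ there is a local coordinate $w$ with $v=w^d$ and
\[
\log z=\log w+\sum_{s\ge0}a_sw^{-s}.
\]
The large roots are $z_j=z(\zeta^jw)$, where $w^d=E$ and $\zeta=e^{2\pi i/d}$. Therefore
\[
\log\frac{z_j}{z_l}=\log\zeta^{j-l}+\sum_{s\ge1}a_s(\zeta^{-js}-\zeta^{-ls})w^{-s}.
\]

Let $j\not\equiv l \pmod d$. We claim that some term with $1\le s\le d-1$ is nonzero. Otherwise $z_j=\zeta^{j-l}z_l(1+O(|w|^{-d}))$. Since $v(z_j)=v(z_l)$, it follows that $v(\zeta^{j-l}z_l)-v(z_l)=O(1)$ as $w\to\infty$. Then $v_k(\zeta^{k(j-l)}-1)=0$ for all $k\ge1$, and by conjugation for all $k$. So $v$ has period $(j-l)/d$, a contradiction.

The same argument applies to $v(1/z)$ and the small roots. Hence, as $E\to\infty$ along any ray outside a finite set of directions, the imaginary parts of the $2d$ roots $\theta$ differ pairwise by at least $c|E|^{-1+1/d}$. The roots stay at mutual distance at least $c$, so factoring $v-E$ gives
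\[
|v(\theta)-E|\ge c|E|\min\bigl(1,\operatorname{dist}(\theta,\text{roots})\bigr).
\]
On the line halfway between two consecutive roots we thus have $|v-E|\ge c|E|^{1/d}$. Choose a non-real $E_1$ far out on such a ray, then a disk $U$ containing $E_1$ and the spectrum, and then $y_0$ large. Condition ($*$) holds.

\underline{Case (b).} Let $e_0\in I:=[\min v_0-1,\max v_0+1]$. Choose $y_0$ and a disk $U_0$ centered at $e_0$ such that $v_0$ omits $\overline{U_0}$ on $\im\theta=\pm y_0$. On a small disk in $U_0\setminus\R$, the roots of $v_0=e$ in the strip are simple and are holomorphic functions $\theta_j(e)$.

Suppose that $\im(\theta_j-\theta_l)\equiv0$ for some $j\neq l$. Then $\theta_j-\theta_l$ is a real constant, not an integer, and it is a period of $v_0$. This is excluded. So for some non-real $e_1\in U_0$ the roots have distinct imaginary parts. For large $|\lambda|$, ($*$) holds with $U=\lambda U_0$ and $E_1=\lambda e_1$. Finitely many disks $U_0$ cover $I$, and $\lambda I$ contains the spectrum when $|\lambda|\ge2$. Nothing here depends on $\omega$.

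\underline{The case $\kappa(E_0)=1$.} Choose $y_0$ such that $L(E_0,y)=L(E_0)+2\pi|y|$ for $|y|\le2y_0$. By continuity, convexity and quantization, $L(E,\cdot)$ has slope $\pm2\pi$ near $\pm y_0$ for all $E$ near $E_0$. For non-real $E$ it has slope $0$ near $y=0$. So there is exactly one simple turning point on each side, and small disks centered at $E_0$ are admissible. \qed

\begin{remark}
In case (a) we may arrange ($*$) with $4$ in place of $3$. Then ($*$) survives perturbations of $v$ that are uniformly small on $|\im\theta|\le y_0$. So the conclusion of Theorem \ref{thm:main} also holds on an open and dense set of entire potentials, and this set does not depend on $\omega$.
\end{remark}

\section{Elimination of double resonances}\label{sec:double}

Let $U,y_0,E_1$ be as in Definition \ref{def:adm}. By (L1) we may assume that $\im E_1>0$. Fix $E_0\in U\cap\R$ with $L(E_0)>0$, and let $\Gamma\subset U$ be the segment from $E_0$ to $E_1$. By \eqref{eq:min} there is $L_*>0$ such that $L(E,y)\ge L_*$ for all $E$ near $\Gamma$ and all $y$. Let $\cK$ be a compact neighborhood of $\Gamma\times[-y_0,y_0]$ on which this bound holds.

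For a large power of two $X$, let $Q=Q(X)$ be the largest denominator not exceeding $\exp((\log X)^{1/3})$. Put $B=B(X)=Q^{\log Q}$. For every fixed $K$,
\begin{equation}\label{eq:QB}
Q\ge\frac{(\log X)^{1/3}}{\beta+1},\qquad B=X^{o(1)},\qquad Q^K=o(B),\qquad B^K=e^{o(Q)} .
\end{equation}

\begin{theorem}\label{thm:typical}
There are an open interval $J\ni E_0$ and $\delta_0>0$ such that $\mu$-almost every $E\in J$ has the following two properties.
\begin{enumerate}
\item[(I)] Let $X$ be a large power of two, let $X/B^4\le m\le X$ with $b(m)\le\delta_0$, and let $|n|\le4X$ and $\theta\in\T$. If $(E,\theta)$ and $(E,\theta+n\omega)$ are both $m$-resonant, then $\|(n+k)\omega\|<e^{-m/B}$ for some $|k|\le3m$.
\item[(II)] Let $\eps>0$ and let $n$ be large with $b(n)\le\delta_0$. If $|\lambda_{n,i}(\theta)-E|\le e^{-\eps n}$, then $|\lambda_{n,i}'(\theta)|>e^{-\eps n}$.
\end{enumerate}
The thresholds for $X$ and $n$ may depend on $E$ and $\eps$, but not on $\theta$.
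\end{theorem}

For $\xi\in\T$ define the closed set
\[
\cE(m,\xi)=\left\{E\in\C:\ \begin{array}{l}(E,\theta)\text{ and }(E,\theta+\xi+k\omega)\text{ are both $m$-resonant}\\ \text{for some $\theta$ with }|\im\theta|\le y_0\text{ and some }|k|\le m/20\end{array}\right\}.
\]

\subsection{Zero count}
For a $2\times2$ matrix $P$ with $\|P\|\le 2$, put $f_P(E,\theta)=\tr(PM_N(E,\theta))$.

Let $E_*\in\Gamma$ and let $\tau>0$ be small. To each turning point $y_*\in(-y_0,y_0)$ of $L(E_*,\cdot)$ we attach the \emph{window} $\{\theta\in\C/\Z:|\im\theta-y_*|<\tau\}$. By (L2) and (R3), if $E$ is close to $E_*$ and $m$ is large, every $m$-resonant point $(E,\theta)$ with $|\im\theta|\le y_0$ lies in a window.

\begin{lemma}\label{lem:count}
Let $y_*$ have multiplicity $\nu$. There are $r,\eta_0>0$ such that the following holds for large $N$ with $\|N\omega\|\le\eta_0$, for $\|P-I\|\le\eta_0$ and for $|E-E_*|\le r$. The function $f_P(E,\cdot)$ has no zero within $\eta_0$ of the boundary of the window, and has $(\nu+o(1))N$ zeros in the window.
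\end{lemma}

\begin{proof}
Near the two boundary lines the cocycle is uniformly hyperbolic. Let $\Pi(\theta)$ be the projection onto the unstable direction along the stable one. Then $M_N(I-\Pi)$ is exponentially small. The matrix $M_N\Pi(\theta)$ has the same kernel as $\Pi(\theta)$. Its range is the unstable direction at $\theta+N\omega$, which is close to the range of $\Pi(\theta)$.

So $M_N$ is a scalar multiple of a matrix close to $\Pi(\theta)$. Since $\tr\Pi=1$, we get $|f_P|\asymp\|M_N\|$ near the boundary lines. Hence the number of zeros in the window does not depend on $E$. Also, near $y_*\pm\tau$ the affine functions $N^{-1}\int\log|f_P(E_*,x+iy)|\,dx$ converge to $L(E_*,y)$, and so do their slopes. The argument principle gives the count.
\end{proof}

The integers $N$ with $\|N\omega\|\le\eta_0$ have bounded gaps. Given $m$, we always take for $N$ the largest such integer with $N\le m$.

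\begin{lemma}\label{lem:zero}
There are $c,\eps_1,\delta>0$, depending only on $\cK$, such that the following holds for large $N$ with $b(N)\le\delta$. Let $(E,\theta)$ be $N$-resonant with $(E,\im\theta)\in\cK$, and put $D_j=D(\theta-j\omega,4e^{-cN})$ for $N/10\le j\le9N/10$. Then:
\begin{enumerate}
\item[(i)] the disks $D_j$ are disjoint in $\C/\Z$;
\item[(ii)] $u_N(E,\cdot)\le L(E,\im\theta)-\eps_1$ on each $D_j$;
\item[(iii)] there are points $\theta_j$ such that $f_P(E,\cdot)$ has a zero in $D_j$ whenever $|f_P(E,\theta_j)|\ge N^{-2}\|M_N(E,\theta_j)\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $L=L(E,\im\theta)$ and $\eps=L_*/20$. By (R2), $u_N(\theta-j\omega)<L-\eps$. Take $c,\delta$ from Lemma \ref{lem:LDT} for the deviation $\eps/10$, and decrease $\delta$ so that $\delta<c/2$.

By \eqref{eq:cf} the centers are separated by $1/(2q'(N))\ge e^{-\delta N}/(2N)$, which gives (i). The derivative bound in (L3) gives (ii) with $\eps_1=\min(\eps,c)/2$.

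For (iii), choose $\theta_j$ within $e^{-cN}$ of $\theta-j\omega$ with $u_N(\theta_j)\ge L-\eps/10$. Suppose that $f_P$ has no zero in $D_j$. By (L3), $L+\eps/100-N^{-1}\log|f_P|$ is then a positive harmonic function on $D_j$. It is at least $\eps$ at the center and at most $\eps/5$ at $\theta_j$. This contradicts Harnack's inequality.
\end{proof}

At $E_1$ the zero count leaves room for only one resonant orbit in each window.

\begin{lemma}\label{lem:simple}
There are $r,\delta,c_1>0$ such that the following holds for large $m$ with $b(m)\le\delta$. If $\cE(m,\xi)$ meets $D(E_1,r)$, then $\|\xi+k\omega\|\le e^{-c_1m}$ for some $|k|\le m$.
\end{lemma}

\begin{proof}
The two resonant points lie in one window at $E_1$, for which $\nu=1$. Apply Lemma \ref{lem:zero} to both. If $\|\xi+k\omega\|>8e^{-cN}$ for all $|k|\le m$, we obtain at least $3N/2$ disjoint disks $D_j$.

For each of the at most $2N$ points $\theta_j$, the inequality in (iii) fails only on a subset of the ball $\|P-I\|\le\eta_0$ of relative volume $O(N^{-4})$. So a single $P$ works for all of them. Then $f_P$ has at least $3N/2$ zeros in the window, contradicting Lemma \ref{lem:count}.
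\end{proof}

\subsection{A subharmonic function that detects double resonances}

\begin{lemma}\label{lem:S}
Let $E_*\in\Gamma$. There are $r,\delta>0$ and $K\ge2$ such that the following holds for large $m$ with $b(m)\le\delta$ and every $\xi\in\T$. There is a continuous subharmonic function $S$ on $D(E_*,r)$ with $-K\le S\le0$ such that
\[
\cE(m,\xi)\cap D(E_*,r)\subset\{S\le-1\},\qquad \{S<-\tfrac16\}\subset\bigcup_{k\in\mathcal N}\cE\bigl([m/K],\xi+k\omega\bigr).
\]
Here $\mathcal N\subset[-m,m]$ is a set of at most $100K$ integers.
\end{lemma}

\begin{proof}
Let $\nu$ be the total multiplicity of the turning points of $L(E_*,\cdot)$ in $(-y_0,y_0)$. Put $\eta=\eps_1/(200(\nu+1))$, with $\eps_1$ from Lemma \ref{lem:zero}. For $\theta$ in the window around $y_*$, write $\ell(\theta)=L(E_*,y_*)$. Since $\eps_1$ does not depend on the windows, we can take $\tau$ and $r$ so small that
\[
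|L(E,\im\theta)-\ell(\theta)|\le\eta\quad\text{in all windows, for }|E-E_*|\le r .
\]
Decrease $r$ so that Lemma \ref{lem:count} applies to each window. Fix matrices $P_1,\dots,P_4$ within $\eta_0$ of $I$ that span the $2\times2$ matrices. Let $Z(E)$ be the list of the zeros of the four functions $f_{P_i}(E,\cdot)$ in the windows, with multiplicity. It has at most $4(\nu+1)N$ entries. Define
\[
S(E)=\frac2{\eps_1N}\sum_{\zeta\in Z(E)}\Bigl(\max\bigl\{u_N(E,\zeta),\,u_N(E,\zeta+\xi)\bigr\}-\ell(\zeta)-2\eta\Bigr).
\]

The summand is a continuous plurisubharmonic function of $(E,\zeta)$, and no zero crosses the boundary of a window. So $S$ is continuous. It is subharmonic off the discrete set where distinct zeros of one $f_{P_i}$ collide, and hence everywhere. By (L3) each summand lies in $[-C,0]$.

Let $E\in\cE(m,\xi)$, with resonant points $\theta$ and $\theta+\xi+k\omega$. For $N/5\le j\le4N/5$, both $j$ and $j+k$ lie in $[N/10,9N/10]$. We have $\max_i|f_{P_i}|\ge c'\|M_N\|$ for some $c'>0$, so Lemma \ref{lem:zero}(iii) gives $\zeta\in Z(E)$ within $4e^{-cN}$ of $\theta-j\omega$. Then $\zeta+\xi$ is within $4e^{-cN}$ of $(\theta+\xi+k\omega)-(j+k)\omega$. By Lemma \ref{lem:zero}(ii), applied to both resonant points, the summand at $\zeta$ is at most $-\eps_1$. By Lemma \ref{lem:zero}(i) we obtain at least $N/2$ distinct such $\zeta$. Thus $S(E)\le-1$.

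Now let $S(E)<-1/6$. If all summands were at least $-4\eta$, we would have $S(E)\ge-32/200>-1/6$. So for some $\zeta$ both $u_N(E,\zeta)$ and $u_N(E,\zeta+\xi)$ are less than $L(E,\im\zeta)-\eta$. By Lemma \ref{lem:res}, for $K$ large there are $k_1,k_2\in[0,N]$ such that $\zeta+k_1\omega$ and $\zeta+\xi+k_2\omega$ are $[m/K]$-resonant. It remains to take for $\mathcal N$ a $[m/K]/20$-net of integers in $[-m,m]$.
\end{proof}

\subsection{Propagation in the energy}

\begin{lemma}\label{lem:prop}
Let $E_*\in\Gamma$. There are $\delta>0$ and arbitrarily small $t_0>0$ such that the following holds for some constant $K_1$. Let $0<\rho\le t_0$ and $A=(\log\frac1\rho)^{K_1}$. Suppose that $m\ge K_1A$, that $b\le\delta$ on $[m/A,m]$, and that
\[
\area\bigl(\cE(m,\xi)\cap D(E_*,t_0)\bigr)\ge\rho .
\]
Then for every disk $D'\subset D(E_*,t_0)$ there are $m'\in[m/A,m]$ and $|k|\le2(m-m')$ with
\[
\area\bigl(\cE(m',\xi+k\omega)\cap D'\bigr)\ge\area(D')/K_1 .
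\]
\end{lemma}

\begin{proof}
Take $r,\delta,K$ from Lemma \ref{lem:S}, and let $t_0$ be small in terms of $r$ and $K$. By averaging over centers, there is $z\in D(E_*,2t_0)$ such that
\begin{equation}\label{eq:fat}
\area\bigl(\cE(m,\xi)\cap D(z,t)\bigr)\ge t^8
\end{equation}
holds with $t=\rho$.

We claim that \eqref{eq:fat}, for any $t\le3t_0$, implies $S\le-1/5$ on $D(z,t)$. Let $F=\cE(m,\xi)\cap\overline{D(z,t)}$. Let $g$ be the Green potential in $D(z,r/2)$ of normalized area measure on $F$. Then $g\le4\log\frac1t+C$ everywhere, and $g\ge\log\frac1t-C$ on $D(z,t)$, with $C=C(r)$. The function $S+g/\max g$ is subharmonic off $F$, and is nonpositive on $F$ and on $\partial D(z,r/2)$. So it is nonpositive throughout, and the claim follows when $t_0$ is small.

By Lemma \ref{lem:S}, $D(z,t)$ is therefore covered by $100K$ sets $\cE([m/K],\xi+k\omega)$ with $|k|\le m$. One of them meets $D(z,t)$ in area at least $\pi t^2/(100K)\ge t^4$. So \eqref{eq:fat} holds again after the replacement
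\[
(m,\xi,t)\ \longmapsto\ \bigl([m/K],\ \xi+k\omega,\ \min(\sqrt t,3t_0)\bigr).
\]
After at most $\log_2\log\frac1\rho+1$ steps we reach $t=3t_0$. One more step covers $D(z,3t_0)\supset D'$ by $100K$ sets, and we choose the one that meets $D'$ in the largest area.

Each step divides the scale by at most $2K$, so the total loss is a power of $\log\frac1\rho$. The shift of $k$ in each step is at most twice the decrease of the scale.
\end{proof}

\begin{proposition}\label{prop:area}
There are a disk $D_0$ centered at $E_0$ and constants $\rho_0,\delta_1,K_2>0$ such that the following holds. Let $0<\rho\le\rho_0$ and $A=(\log\frac1\rho)^{K_2}$. Suppose that $m\ge A^2$, that $b\le\delta_1$ on $[m/A,m]$, and that $\|\xi+k\omega\|\ge e^{-m/A}$ for all $|k|\le2m$. Then
\[
\area(\cE(m,\xi)\cap D_0)<\rho .
\]
\end{proposition}

\begin{proof}
The disks $D(E_*,t_0)$ of Lemma \ref{lem:prop} cover the compact connected set $\Gamma$. So there is a finite chain $D_0,\dots,D_s$ of them in which consecutive disks intersect, $D_0$ is centered at $E_0$, and $D_s$ lies in the disk of Lemma \ref{lem:simple}. Fix a disk inside each intersection $D_i\cap D_{i+1}$.

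Suppose that the area in $D_0$ is at least $\rho$. If $\rho_0$ is small, Lemma \ref{lem:prop} passes this lower bound from each disk to the next. If $K_2$ is large, we end with $m'\ge m/\sqrt A$ and $|k|\le2(m-m')$ such that $\cE(m',\xi+k\omega)$ meets $D_s$. By Lemma \ref{lem:simple}, for some $|k'|\le2m$ we have
\[
\|\xi+k'\omega\|\le e^{-c_1m/\sqrt A}<e^{-m/A},
\]
contrary to the hypothesis.
\end{proof}

\subsection{From area to the density of states}
Shrink $D_0$ so that its closure lies in the disk of Lemma \ref{lem:S} at $E_0$, and so that $L>0$ on its closure. Let $J\ni E_0$ be an open interval with $\bar J\subset D_0$.

\begin{proposition}\label{prop:dos}
There are $a,\delta_2>0$ such that the following holds for large $X$. If $X/B^5\le m\le X$, $b(m)\le\delta_2$, and $\|\xi+k\omega\|\ge e^{-m/\sqrt B}$ for all $|k|\le3m$, then
\[
\mu(\cE(m,\xi)\cap J)\le e^{-aQ}.
\]
\end{proposition}

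\begin{proof}
Take $S$ from Lemma \ref{lem:S} at $E_0$, and put $\psi=\max(S,-\frac16)-S$. Then $0\le\psi\le K$, and $\psi\ge5/6$ on $\cE(m,\xi)\cap D_0$. By \eqref{eq:QB}, Proposition \ref{prop:area} applies with $\rho=e^{-Q^2}$ to each of the sets $\cE([m/K],\xi+k\omega)$, $k\in\mathcal N$. Hence
\[
\area(\{\psi>0\}\cap D_0)\le100Ke^{-Q^2}.
\]

Let $\chi\ge0$ be smooth, supported in $D_0$ and equal to $1$ on $J$. The function $\psi$ is the difference of two uniformly bounded subharmonic functions on a larger disk. So $\Delta(\chi\psi)$ is a measure of uniformly bounded total variation.

Since $b(Q)\to0$, we may use Lemma \ref{lem:mod} with $N=Q$. Let $\tilde L$ be a mollification of $L$ at scale $e^{-CQ}$. On $D_0$ we then have $|L-\tilde L|\le e^{-cQ}$ and $|\Delta\tilde L|\le C'e^{2CQ}$. As $\Delta L=2\pi\mu$,
\[
2\pi\int\chi\psi\,d\mu=\int\chi\psi\,\Delta\tilde L+\int(L-\tilde L)\,\Delta(\chi\psi)\le C''\bigl(e^{2CQ-Q^2}+e^{-cQ}\bigr).\qedhere
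\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:typical}]
We begin with (I). Fix $X$ and a power of two $\tilde m\in[X/B^5,X]$ with $b(\tilde m)\le\delta_2$. Consider the integers $|n|\le4X$ for which $\xi=n\omega$ satisfies the hypothesis of Proposition \ref{prop:dos} at scale $\tilde m$. Choose among them a maximal $\tilde m/20$-separated set. It has $O(B^5)$ elements $n'$. Let $\mathcal F_X$ be the union of the sets $\cE(\tilde m,n'\omega)\cap J$ over all such $\tilde m$ and $n'$. By \eqref{eq:QB},
\[
\mu(\mathcal F_X)\le B^6e^{-aQ}\le e^{-aQ/2},
\]
and this is summable over $X=2^j$.

Let $\delta_0\le\delta_2/2$. Suppose that (I) fails at $X$ for some $m,n,\theta$, and take $\tilde m\in(m/2,m]$. Then $n$ is one of the integers considered above, so it is within $\tilde m/20$ of some $n'$. Thus $E\in\mathcal F_X$. The Borel--Cantelli lemma gives (I).

For (II) it suffices to treat a sequence of values $\eps\to0$. Use \eqref{eq:Th} and Lemma \ref{lem:mod} with $N=[\eps n/(2C)]$. If $\delta_0$ is small and $b(n)\le\delta_0$, each interval of Lemma \ref{lem:sard} that meets $J$ has $\mu$-measure at most $e^{-c'\eps n}$. Since $\sum_n n^5e^{-c'\eps n}<\infty$, the Borel--Cantelli lemma gives (II).
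\end{proof}

\section{Weak Liouville scales}\label{sec:weak}

In this section and the next, $E$ is a fixed energy with properties (I) and (II), and with $L:=L(E)>\beta$. We also fix $\theta\in\T$ and a nonzero polynomially bounded solution $\phi$. Transfer matrices are taken at $(E,\theta)$ unless indicated otherwise. A \emph{site} $n$ is called $m$-resonant if $(E,\theta+n\omega)$ is. When we use (I) at a length $x$, $X$ is the power of two with $X/2<x\le X$, and $B=B(X)$. We prove the bounds at positive sites; negative sites are treated in the same way.

\begin{theorem}\label{thm:weak}
For every $\eps>0$ there is $\delta>0$ such that $|\Phi(\pm x)|\le e^{-(L-\eps)x}$ for all large $x$ with $b(2x)\le\delta$.
\end{theorem}

\subsection{Lower bounds for transfer matrices}
The following three lemmas do not assume that we are at a weak Liouville scale, and the last two are used again in Section \ref{sec:strong}.

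\begin{lemma}\label{lem:origin}
There are $K_0\in\mathbb N$ and $\delta>0$ such that, for large $m$ with $b(2K_0m)\le\delta$, some site $n_0$ with $|n_0|\le K_0m$ is $m$-resonant.
\end{lemma}

\begin{proof}
Apply \eqref{eq:star} on $[-N,N]$ at $x=0$. With (L3) and the polynomial bound on $\phi$, it gives $u_{2N}(\theta-N\omega)\le L/2+o(1)$. Now use Lemma \ref{lem:res} with $\eps=L/3$.
\end{proof}

\begin{lemma}\label{lem:side}
For $\eps>0$ there is $\delta>0$ such that the following holds. If $n$ is large, $b(n)\le\delta$ and $[n,n^2]$ contains a denominator, then $\|M_{[0,n]}\|$ and $\|M_{[-n,0]}\|$ are at least $e^{(L-\eps)n}$.
\end{lemma}

\begin{proof}
Suppose that $\|M_{[0,n]}\|<e^{(L-\eps)n}$. Let $s=[\eps'n]$ with $\eps'$ small. Then $u_{n-2s}(\theta+s\omega)<L-\eps/4$. By Lemma \ref{lem:res}, some site $n_1\in[s,n-s]$ is $m$-resonant, where $m=[n/K]$. Enlarge $K$ so that $(K_0+3)m<s$, and take $n_0$ from Lemma \ref{lem:origin}.

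For $|k|\le3m$ we have $0<n_1-n_0+k<n$. By \eqref{eq:cf},
\[
\|(n_1-n_0+k)\omega\|\ge\frac1{2n^2}>e^{-m/B}.
\]
This contradicts (I). The other interval is treated in the same way.
\end{proof}

The next lemma says that the resonance at the origin is of first order in the phase.

\begin{lemma}\label{lem:first}
For $0<\eps<L/10$ there is $\delta>0$ such that the following holds. If $N$ is large, $b(2N)\le\delta$ and $[2N,N^2]$ contains a denominator, then for real $t$,
\[
e^{-(2L-2\eps)N}\le|t|\le e^{-\eps N}\quad\Longrightarrow\quad\|M_{[-N,N]}(\theta+t)\|\ge|t|\,e^{(2L-\eps)N}.
\]
\end{lemma}

\begin{proof}
Put $\sigma=\eps/10$. We use Lemma \ref{lem:side} with $\sigma$ in place of $\eps$, for $n=N$ and $n=2N$. By \eqref{eq:star} on $[0,2N]$ and $[-2N,0]$, and then on $[-N,N]$,
\begin{equation}\label{eq:ends}
|\Phi(\pm N)|\le e^{-(L-4\sigma)N},\qquad\|M_{[-N,N]}\|\le e^{6\sigma N}.
\end{equation}
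Choose standard basis vectors $e,e'$ with
\begin{equation}\label{eq:cols}
|M_{[-N,0]}e|,\ |M_{[0,N]}^{-1}e'|\ \ge\ \tfrac12e^{(L-\sigma)N}.
\end{equation}
Put $f(z,\vartheta)=\det(M_{[-N,N]}(z,\vartheta)e,e')$. Up to sign, $f$ is the Dirichlet determinant $\det(z-H_\Lambda(\vartheta))$ of an interval $\Lambda=[n_-,n_+]$, where $n_-\in\{-N,-N+1\}$ and $n_+\in\{N-2,N-1\}$.

By \eqref{eq:ends}, the restriction of $\phi$ to $\Lambda$ is an approximate eigenvector. So $H_\Lambda(\theta)$ has an eigenvalue $\lambda=\lambda(\theta)$ with $|\lambda-E|\le e^{-(L-5\sigma)N}$. By (L3), \eqref{eq:cols} still holds at energy $\lambda$, with $\frac14$ in place of $\frac12$.

Let $\psi$ be the eigenvector. The corner entry of the resolvent of $H_\Lambda$ is $\pm1/f$. Comparing residues at $\lambda$ gives
\[
|\partial_zf(\lambda,\theta)|=\frac{\|\psi\|^2}{|\psi_{n_-}\psi_{n_+}|}\ge\frac{|(\psi_0,\psi_{-1})|}{|\psi_{n_-}|}\cdot\frac{|(\psi_0,\psi_{-1})|}{|\psi_{n_+}|}\ge e^{(2L-3\sigma)N},
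\]
because the two quotients are the two norms in \eqref{eq:cols} at energy $\lambda$.

By (II), $|\lambda'(\theta)|\ge e^{-2\sigma N}$. Since $\partial_\vartheta f=-\lambda'\partial_zf$ at $(\lambda,\theta)$, we get $|\partial_\vartheta f(\lambda,\theta)|\ge e^{(2L-5\sigma)N}$. By (L3), replacing $\lambda$ by $E$ changes this derivative by at most $e^{(L+6\sigma)N}$. Taylor's formula, (L3) and \eqref{eq:ends} now give
\[
|f(E,\theta+t)|\ge|t|e^{(2L-6\sigma)N}-t^2e^{(2L+\sigma)N}-e^{6\sigma N}\ge|t|e^{(2L-\eps)N}
\]
in the stated range of $t$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:weak}}
Let $\eps'$ be small and put $s=[\eps'x]$, $n=2x-2s$. If $u_n(\theta+s\omega)\ge L-\eps'$, then \eqref{eq:star} on $[s,2x-s]$ and (L3) give the desired bound on $\Phi(x)$.

Suppose instead that $u_n(\theta+s\omega)<L-\eps'$. By Lemma \ref{lem:res}, some site $n_1\in[s,2x-s]$ is strongly $[x/K]$-resonant. Enlarge $K$ so that $(K_0+3)x/K<s$. Let $q=q(2x)$ and $q'=q'(2x)$, and let $p/q$ be the convergent. We derive a contradiction in two cases. All scales used below lie between $x^{1-o(1)}$ and $2x$, so $b\le2\delta$ at each of them.

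\underline{Case 1: $\log q'\le x/B^2$.} Let $m=[x/K]$ and take $n_0$ from Lemma \ref{lem:origin}. For $|k|\le3m$ we have $0<n_1-n_0+k<2x\le q'$. Hence $\|(n_1-n_0+k)\omega\|\ge1/(2q')>e^{-m/B}$, which contradicts (I).

\underline{Case 2: $\log q'>x/B^2$.} The inequality $b(2x)\le\delta$ gives $\log q'\le\delta q+\log(2x)$, and so $\log q'\le2\delta q$. Put $N=[\frac5L\log q']+1$. If $\delta$ is small in terms of $L$, $K$ and $\eps'$, then
\[
2N\le\min\bigl(q,[x/K]\bigr),\qquad N<s,\qquad q\le N^2 .
\]
Write $n_1=\ell q+j$ with $|j|\le q/2$, and put $t=\ell(q\omega-p)$. Then $\theta+n_1\omega=\theta+j\omega+t$ in $\T$, and
\[
|t|\le3x/q'\le e^{-LN/11}.
\]

\underline{Case 2.1: $|j|>N/4$.} Let $m=[N/K']$, with a constant $K'$ so large that $|t|\le C_1^{-m}$ and $(K_0+3)m<N/4$. By (R1) the site $j$ is $m$-resonant. Take $n_0$ from Lemma \ref{lem:origin}. For $|k|\le3m$ we have $0<|j-n_0+k|<q$, and so $\|(j-n_0+k)\omega\|\ge1/(2q)>e^{-m/B}$. Since $m\ge X/B^4$, this contradicts (I).

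\underline{Case 2.2: $|j|\le N/4$.} Now $\ell\ne0$, because $n_1\ge s>N$. So $|t|\ge1/(2q')\ge\frac12e^{-LN/5}$. Lemma \ref{lem:first} with $\eps=L/20$ gives
\[
\|M_{[-N,N]}(\theta+t)\|\ge\tfrac12e^{7LN/4}.
\]
On the other hand, $(E,\theta+t+j\omega)$ is $2N$-resonant. By \eqref{eq:star} at the point $j$ and (L3), the same norm is at most $e^{(5L/4+o(1))N}$. This is again a contradiction. \qed

\section{Strong Liouville scales}\label{sec:strong}

\begin{theorem}\label{thm:strong}
For all $\eps,\delta>0$ we have $|\Phi(\pm x)|\le e^{-(L-\beta-\eps)x}$ for all large $x$ with $b(2x)>\delta$.
\end{theorem}

\begin{proof}
Fix $0<\sigma<\min(\eps,\delta,L-\beta)/20$. Let $q=q(2x)$ and $q'=q'(2x)$, and let $p/q$ be the convergent. Put
\[
\ell_1=2[x/q]+2\le6x/q,\qquad t_\ell=\ell(q\omega-p),\qquad r_\ell=|\Phi(\ell q)| .
\]
The hypothesis says that $qq'>2xe^{\delta q}$. So by \eqref{eq:cf},
\begin{equation}\label{eq:t}
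e^{-(\beta+\sigma)q}\le|t_\ell|\le3e^{-\delta q}\qquad(1\le\ell\le\ell_1).
\end{equation}
Since $b(q)\to0$, Lemmas \ref{lem:side} and \ref{lem:first} apply with $\sigma$ in place of $\eps$, at $n=q$ and $N=[q/2]$.

We first estimate $\Phi$ between consecutive multiples of $q$. By Lemma \ref{lem:side}, (L3) and \eqref{eq:t},
\[
\|M_{[\ell q,(\ell+1)q]}\|=\|M_{[0,q]}(\theta+t_\ell)\|\ge\tfrac12e^{(L-\sigma)q}\qquad(0\le\ell<\ell_1).
\]
Hence \eqref{eq:star} gives
\begin{equation}\label{eq:between}
|\Phi(\ell q+j)|\le e^{3\sigma q}\bigl(e^{-Lj}r_\ell+e^{-L(q-j)}r_{\ell+1}\bigr)\qquad(0\le j\le q).
\end{equation}

Next we estimate the peaks. For $1\le\ell<\ell_1$, Lemma \ref{lem:first} and \eqref{eq:t} give
\[
\|M_{[\ell q-N,\ell q+N]}\|=\|M_{[-N,N]}(\theta+t_\ell)\|\ge e^{(L-\beta-2\sigma)q}.
\]
Apply \eqref{eq:star} on this interval at its midpoint, and bound $\Phi(\ell q\pm N)$ by \eqref{eq:between}. We obtain
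\[
r_\ell\le\gamma\max(r_{\ell-1},r_\ell,r_{\ell+1}),\qquad\gamma=e^{-(L-\beta-8\sigma)q}<1 .
\]
By induction on $i$, $r_\ell\le\gamma^iR$ for $i\le\ell\le\ell_1-i$, where $R=\max_{0\le\ell\le\ell_1}r_\ell$. Note that $R$ is bounded by a polynomial in $x$. In particular $r_\ell\le\gamma^\ell R$ for $\ell=[x/q]$ and for $\ell=[x/q]+1$. By \eqref{eq:between} and $q<2x$,
\[
|\Phi(x)|\le2e^{3\sigma q}\gamma^{x/q}R\le e^{-(L-\beta-15\sigma)x}.\qedhere
\]
\end{proof}

\section{Large deviation estimates}\label{sec:LDT}

Lemma \ref{lem:LDT} is a variant of estimates in \cite{BJ,HZ,Han}. We prove it in the form used above.

\subsection{Proof of Lemma \ref{lem:LDT}}
On a strip slightly larger than the one in question, $u=u_N(E,\cdot)$ is subharmonic, $0\le u\le C$, and $|u(\theta+\omega)-u(\theta)|\le C/N$. Let $d$ denote the distance in $\C/\Z$, and fix $\eta\in(0,1/4)$. By the Riesz representation,
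\[
u(\theta)=u^\eta(\theta)-\int\log^+\frac\eta{d(\theta,\zeta)}\,d\sigma(\zeta).
\]
Here $\sigma\ge0$ has mass at most a constant $C_0$ independent of $N,E,\eta$. The functions $u^\eta\ge u$ form a bounded equicontinuous family for fixed $\eta$.

Let $R=[\eps'N]$ with $\eps'$ small, and average over $\theta+j\omega$, $0\le j<R$. Unique ergodicity and $\int u(x+iy)\,dx\ge L(E,y)$ give
\begin{equation}\label{eq:avg}
u(\theta)\ge L(E,\im\theta)-C\eps'-o(1)-\frac1R\int\sum_{j<R}\log^+\frac\eta{d(\theta+j\omega,\zeta)}\,d\sigma(\zeta).
\end{equation}
The inner sum equals $\int_0^\eta n(t)\,dt/t$, where $n(t)$ counts the $j<R$ with $d(\theta+j\omega,\zeta)<t$. Let $q=q(N)$ and $q'=q'(N)$. By \eqref{eq:cf},
\[
n(t)\le1+4q't\qquad\text{and}\qquad n(t)\le\frac{2N}q(1+4qt).
\]
Use the first bound for $t\le N/(qq')$ and the second for larger $t$. The inner sum is then at most
\[
N\Bigl(\frac4q+2b(N)+8\eta\Bigr)+\max_{j<R}\log^+\frac1{d(\theta+j\omega,\zeta)} .
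\]
Choose $\eps'$ small in terms of $\eps$, and then $\eta$ and $\delta$ small in terms of $\eps\eps'$. By \eqref{eq:avg}, the inequality $u(\theta)<L(E,\im\theta)-\eps$ then forces
\[
W(\theta):=\int\max_{j<R}\log^+\frac1{d(\theta+j\omega,\zeta)}\,d\sigma(\zeta)\ge\frac{\eps R}2 .
\]
By Jensen's inequality,
\[
e^{W(\theta)/(2C_0)}\le1+\frac1{C_0}\int\sum_{j<R}d(\theta+j\omega,\zeta)^{-1/2}\,d\sigma(\zeta).
\]
Write $\theta=x+iy$. Since $d(\theta+j\omega,\zeta)\ge\|x+j\omega-\operatorname{Re}\zeta\|$, the integral of the right side in $x$ is $O(R)$. Since $d(\theta+j\omega,\zeta)\ge|y-\im\zeta|$, the right side is also bounded by a function of $y$ alone whose integral is $O(R)$. Chebyshev's inequality gives (i) and (ii). \qed

\subsection{Proof of Lemma \ref{lem:res}}
By Lemma \ref{lem:LDT}(i), there is a point within $e^{-cN}$ of $\theta$, on the same horizontal line, where $u_N\ge L(E,\im\theta)-\eps/2$. So at some point $\theta'$ in between we have $\|\partial_\theta M_N\|\ge e^{cN}\|M_N\|$. From now on all matrices are taken at $\theta'$. Put
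\[
F(k)=\|M_{[0,k]}\|\,\|M_{[k,N]}\|,\qquad0\le k\le N,
\]
and let $k$ maximize $F$. The product rule gives $\|\partial_\theta M_N\|\le CNF(k)$, so $F(k)\ge e^{cN/2}\|M_N\|$. We have $F(0)=F(N)=\|M_N\|$, and $\log F$ is Lipschitz. Hence $k\in[m,N-m]$ for $m=[N/K]$, if $K$ is large.

Choose unit vectors $e,e'$ such that
\[
w=\frac{M_{[0,k]}e}{\|M_{[0,k]}\|}\qquad\text{and}\qquad w'=\frac{M_{[k,N]}^{-1}e'}{\|M_{[k,N]}\|}
\]
are unit vectors. Then $|\det(w,w')|=|\det(M_Ne,e')|/F(k)\le e^{-cN/2}$. After multiplying $e'$ by a unimodular number, we have $|w-w'|\le2e^{-cN/2}$.

Let $T_n=M_n(\theta'+k\omega)$ for $|n|\le m$. Then
\[
|T_nw|\,|T_nw'|\le\frac{F(k+n)}{F(k)}\le1,\qquad|T_nw-T_nw'|\le2C^me^{-cN/2}\le\frac12,
\]
if $K$ is large. So $|T_nw|\le3/2$. Replacing $\theta'$ by $\theta$ changes $T_n$ by at most $C^me^{-cN}\le1/2$. Thus $(E,\theta+k\omega)$ is strongly $m$-resonant. \qed

\subsection{Proof of Lemma \ref{lem:mod}}
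Apply Lemma \ref{lem:LDT}(ii) with $\eps=\frac1{20}\min L$. We find $y\in[0,e^{-cN}]$ such that $u_N(E,x+iy)\ge L(E,y)-\eps$ for all $x$. By (R2) and \eqref{eq:min}, this line carries no $N$-resonant point at energy $E$.

By (R1) and (R3), the cocycle at height $y$ is uniformly hyperbolic for all energies in $D(E,C_1^{-N})$. On that disk $L(\cdot,y)$ is harmonic and bounded. So $|L(E',y)-L(E,y)|\le CC_1^N|E'-E|$ on the disk of half the radius. Finally, $L$ is bounded and convex in $y$, hence Lipschitz in $y$. Passing from height $y$ to height $0$ therefore costs $O(e^{-cN})$. \qed

\subsection{Proof of Lemma \ref{lem:sard}}
Replace $v$ by its Fourier sum of degree $n^2$. This changes it by at most $e^{-cn^2}$ in $C^1(\T)$. Let $\tilde\lambda_i$ be the new eigenvalues and $G(z,\theta)$ the new characteristic polynomial.

The residue formula in the proof of Lemma \ref{lem:first} shows that $\prod_{j\ne i}|\lambda_{n,i}-\lambda_{n,j}|\ge1$. So the eigenvalues are separated by $C^{-n}$. By first order perturbation theory, $\lambda_{n,i}$ and $\tilde\lambda_i$ differ by at most $C^ne^{-cn^2}\le\tau$ in $C^1(\T)$.

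The resultants in $z$ of $G$ and $\partial_\theta G\pm2\tau\,\partial_zG$ are trigonometric polynomials of degree at most $2n^4$. They are equal to
\[
\prod_i\partial_zG(\tilde\lambda_i,\theta)\,\bigl(\pm2\tau-\tilde\lambda_i'(\theta)\bigr).
\]
They do not vanish identically, because a periodic function cannot have a nonzero constant derivative. So each of them has at most $4n^4$ zeros, and each set $\{|\tilde\lambda_i'|\le2\tau\}$ has at most $9n^4$ components. The function $\tilde\lambda_i$ maps each component onto an interval of length at most $2\tau$. The $2\tau$-neighborhoods of these intervals form the required cover. \qed

\end{document}
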